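\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Conjecture}[equation]{Conjecture}
\newtheorem{remark}[equation]{Remark}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
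\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\re}{Re}

\title[$L_p$-cohomology and the flag variety]{$L_p$-cohomology of symmetric spaces and the geometry of the flag variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58A14; Secondary 22E41, 22E46, 53C35}

\begin{document}

\begin{abstract}
For every symmetric space of noncompact type and every $p>2$, we determine the first degree in which the $L_p$-cohomology is nonzero. For these $p$, this is the sharp form of Gromov's conjecture on vanishing below the rank, which was recently proved by Bader, Bader, Bader, and Sauer. For all $p$ outside an explicit finite set, we compute the reduced $L_p$-cohomology in every degree, in terms of local cohomology on the complex flag variety. For $p\leq 2$ and classical groups, we extend the vanishing range from the rank to approximately the middle dimension.
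\end{abstract}
\maketitle

\section{Introduction}

Let $X=G/K$ be a Riemannian symmetric space of noncompact type, with $G$ the identity component of its isometry group. Set
$$n:=\dim X,\qquad r:=\rank_{\IR}G,\qquad \ell:=\rank G-\rank K.$$
For $1<p<\infty$, write $C_p^*(X)$ for the complex of $\IC$-valued forms $f$ such that $f$ and $df$ lie in $L_p$, and write $H_p^k(X)$ for its cohomology. The closure of zero in $H^k_p(X)$ is the torsion $T_p^k(X)$, and the quotient by it is the reduced cohomology $H^k_{p,red}(X)$. With $p':=\frac{p}{p-1}$, Poincar\'e duality \cite[Corollaire 14]{Pan08} reads
\begin{align}\label{duality}
H^{n-k}_{p',red}(X)\cong H^k_{p,red}(X)^*,\qquad T^k_p(X)=0\iff T^{n-k+1}_{p'}(X)=0.
\end{align}
The case $p=2$ was settled by Borel \cite{Bor85}. One has $H^k_{2,red}(X)=0$ for $k\neq\frac n2$. The first nonzero group $H_2^k(X)$ occurs in degree $\frac n2$ if $\ell=0$, and in degree $\frac{n-\ell}{2}+1$ if $\ell>0$. For general $p$, Gromov \cite{Gro93} proposed the following.

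\begin{Conjecture}\label{conj}
$H^k_p(X)=0$ whenever $k<r$ and $1<p<\infty$.
\end{Conjecture}

Partial results were obtained by Bourdon and R\'emy \cite{BR20} and by L\'opez Neumann \cite{LN23}. Stern \cite{Ste24} proved the conjecture for simple $G$ and $p\le 2$. Bader, Bader, Bader, and Sauer \cite{BBBS26} then proved it in full, together with $T^r_p(X)=0$. Bourdon and R\'emy showed that $H_p^r(X)\neq0$ for large $p$ \cite{BR23}. In \cite{BR25} they described the $L_p$-cohomology of the real and complex hyperbolic spaces, and found the critical exponent in degree $r$ for $SL_3(\IR)/SO(3)$.

For a fixed $p$, the rank can be much smaller than the true vanishing range, and our aim is to find that range. The answer involves the flag variety $\cB$ of Borel subalgebras of $\fg_\IC$, on which $K_\IC$ has finitely many orbits. Let $\theta$ be the Cartan involution and $\fa$ a maximal abelian subspace of $\fg^{-\theta}$. Fix positive restricted roots. Let $\rho$ be their half sum, counted with multiplicity, and let $\{H_\alpha\}$ be the basis of $\fa$ dual to the simple roots. For dominant $\nu\in\fa^*$ put
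$$p(\nu):=\inf\Big\{p>2:\ \nu(H_\alpha)<\big(1-\tfrac2p\big)\rho(H_\alpha)\text{ for all simple }\alpha\Big\}\in[2,\infty].$$
Every $K_\IC$-orbit $Q$ has a point $\fb$ which contains a $\theta$-stable Cartan subalgebra $\fh$ of $\fg$ with $\fh^{-\theta}\subset\fa$ \cite{Mat79}. Let $\rho_\fb$ be the half sum of the roots of $\fh$ in $\fg_\IC/\fb$. Using the Killing form, regard $\rho_\fb|_{\fh^{-\theta}}$ as an element of $\fa^*$, and let $\nu_Q$ be its dominant conjugate. Define
$$p_Q:=p(\nu_Q),\qquad Z_p:=\bigcup_{p_Q<p}Q.$$
We call the numbers $p_Q$ the \emph{critical exponents}. All codimensions below are complex.

Section 2 recalls the representation theory we need and shows that $Z_p$ is a closed subvariety. Sections 3 and 4 provide the two analytic tools: homotopy operators obtained from a convolution algebra, and a lemma on changing weights. In Section 5 we combine them to compute the reduced cohomology.

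\begin{theorem}\label{thmA}
Suppose that $2<p<\infty$ is not a critical exponent. Then for every $k$, the $(\fg,K)$-module of $K$-finite vectors in $H^k_{p,red}(X)$ is isomorphic to the algebraic local cohomology $H^k_{Z_p}(\cB,\cO)$. In particular, $H^k_{p,red}(X)\ne0$ if and only if the sheaf $\mathcal H^k_{Z_p}(\cO)$ is nonzero.
\end{theorem}

The exponents $p<2$ are then covered by \eqref{duality}. In Section 6 we locate the first nonzero unreduced group. Here critical exponents are allowed.

\begin{theorem}\label{thmB}
Let $2\le p<\infty$ and $c:=\min\{\codim Q: p_Q\le p\}$. Then
$$H^k_p(X)=H^k_{p'}(X)=0\ \text{ for }k<c,\qquad T^c_p(X)=T^c_{p'}(X)=0.$$
Suppose $p>2$. If some orbit of codimension $c$ has $p_Q<p$, then $H^c_p(X)\neq0$. Otherwise $H^c_p(X)=0$ and $T^{c+1}_p(X)\neq0$.
\end{theorem}

One always has $c\geq r$, so Theorem \ref{thmB} contains Conjecture \ref{conj}; the proof is independent of \cite{BBBS26}. For $p$ near $2$ one has $c=\frac{n-\ell}2$. The theorem also gives the critical exponent in degree $r$. For instance, the $L_p$-cohomology of $SL_m(\IR)/SO(m)$ is nonzero in degree $m-1$ exactly when $p>m-1$ (Corollary \ref{SL}).

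In Section 7 we return to the range $p\le2$ of \cite{Ste24}, where much more vanishes. Let $e$ be the sum of the numbers $\ell$ of the simple factors of $\fg$, except that a factor which is a real form of $\mathfrak{so}(2l,\IC)$, $l\geq4$, contributes its real rank instead. Thus $\ell\le e\le r$.

\begin{theorem}\label{thmC}
Suppose that all simple factors of $\fg$ are classical. Then
$$H^k_p(X)=0\quad\text{for }1<p\le2\text{ and }k\le\frac{n-e}{2},\ k\neq\frac n2.$$
\end{theorem}

When $e=\ell$, Borel's theorem shows that the statement fails in the next degree. For $SL_m(\IR)/SO(m)$, $m\geq3$, the range $k\le m-2$ of Conjecture \ref{conj} becomes $k\le m^2/4$.

These results do not determine $H^k_p(X)$ for all pairs $(k,p)$. We do not compute the reduced cohomology in all degrees at critical exponents, nor the torsion outside the stated ranges. We also do not know whether Theorem \ref{thmC} holds with $e=\ell$ for every $G$.

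\section{Harish-Chandra modules and orbits on the flag variety}

A Harish-Chandra module is a $(\fg,K)$-module $V$ of finite length, and $V^\vee$ is its contragredient. By a \emph{coefficient} we mean a $K$-finite matrix coefficient. Parabolic induction is normalized, and $\Ext$ is taken in the category of all $(\fg,K)$-modules. On $\fa^*$ we write $\lambda\le\mu$ if $\lambda(H_\alpha)\le\mu(H_\alpha)$ for all simple roots $\alpha$ of $G$.

For a standard parabolic subgroup $P=LU$, we set $K_L:=K\cap L$ and $\bar\fu:=\theta\fu$. We write $\fa_P$ for the part of $\fa$ which is central in $\fl$, and split $\rho=\rho_L+\rho_U$. For minimal $P$ we write $\bar\fn$ in place of $\bar\fu$. We use the following known facts.

\smallskip\noindent
(H1) \cite[\S7]{CM82}, \cite[\S6]{HS83}. The coefficients of a Harish-Chandra module $V$ lie in $L_p(G)$ if and only if $\re\mu(H_\alpha)<-\frac2p\rho(H_\alpha)$ for every weight $\mu$ of $\fa$ on $V/\bar\fn V$ and every simple $\alpha$. These modules form a class $\cC_p$ which is closed under subquotients, extensions, and contragredients.

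\smallskip\noindent
(H2) \cite[\S2]{HS83}. Each $H_j(\bar\fu,V)$ is a Harish-Chandra module for $L$. If $H_\alpha\in\fa_P$, its eigenvalues on this module have real part at most $\max_\mu\re\mu(H_\alpha)$, with $\mu$ as in (H1).

\smallskip\noindent
(H3) (Langlands classification \cite[Ch.~IV]{BW00}, \cite[Ch.~VII, VIII]{Kna86}.) An irreducible Harish-Chandra module $\pi$ of $L$ has an $L$-dominant parameter $\nu_\pi\in\fa^*$. It is a quotient of a module induced from $\sigma\otimes e^\nu$ on a standard parabolic subgroup of $L$, with $\sigma$ in the discrete series and $\re\nu=\nu_\pi$. It embeds in the module induced from the opposite parabolic subgroup. Every constituent $\pi'$ of these modules has $\nu_{\pi'}\le\nu_\pi$.

For any tempered $\sigma$ and $L$-dominant $\re\nu$, the coefficients of the induced module at $\exp H$, with $H$ $L$-dominant, are $O\big((1+|H|)^Ne^{(\re\nu-\rho_L)(H)}\big)$ for some $N$. Let $\fa_\pi\subset \fa$ be the common kernel of the simple roots of $L$ orthogonal to $\nu_\pi$. If $H\in\fa_\pi$ is positive on the other simple roots of $L$, then $e^{t(\rho_L-\nu_\pi)(H)}|f(\exp tH)|$ has a nonzero limit as $t\to\infty$ for some coefficient $f$ of $\pi$.

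\smallskip\noindent
(H4) \cite{BB81}, \cite{Vog83}, \cite{HMSW87}, \cite[Ch.~XI]{KV95}. Quasicoherent $D$-modules on $\cB$ are generated by their global sections and have no higher cohomology. For an orbit $Q$, the group $H^j_Q(\cB,\cO)$ vanishes unless $j=\codim Q$. In that degree it is the standard module
$$I_Q\cong\Ind_{\bar P}^G(\sigma\otimes e^{\nu_Q}),$$
for some standard $P$ with $\nu_Q\in\fa_P^*$ and some tempered $\sigma$. It has the infinitesimal character of the trivial module.

\smallskip
Filtering by codimension, we see from (H4) that for a closed $K_\IC$-stable set $Z$, the groups $H^*_Z(\cB,\cO)$ are computed by the Cousin complex \cite{Kem78}
\begin{align}\label{cousin}
I^j_Z:=\bigoplus_{Q\subset Z,\ \codim Q=j}I_Q.
\end{align}
This is a subcomplex of $I^*_\cB$, which is Zuckerman's resolution of the trivial module $\IC$ (see \cite{Joh84}). The closed orbits are those with $\theta\fb=\fb$, or equivalently $p_Q=2$. They have codimension $\frac{n-\ell}2$.

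\begin{lemma}
$Z_p$ is closed.
\end{lemma}
\begin{proof}
Let $\varrho$ be the half sum of the positive roots of $\fg_\IC$, and let $v_Q$ be the relative position of $\fb$ and $\theta\fb$ for $\fb\in Q$. Then $2\nu_Q$ is conjugate to $\varrho-v_Q\varrho$. If $Q'\subset\overline Q$, then $v_{Q'}\le v_Q$ in the Bruhat order.

Suppose $v'=s_\beta v<v$ with $\beta>0$. Put $m:=-\langle v\varrho,\beta^\vee\rangle>0$ and $x:=\varrho-v\varrho$. Then $\varrho-v'\varrho=x-m\beta$ and $\langle x,\beta^\vee\rangle>m$, so $\varrho-v'\varrho$ lies between $x$ and $s_\beta x$. Hence $\nu_{Q'}$ lies in the convex hull of the orbit of $\nu_Q$ under the Weyl group of $\fg_\IC$. Since $\nu_Q$ and the $H_\alpha$ are dominant, $\nu_{Q'}\le\nu_Q$. Thus $p_{Q'}\le p_Q$.
\end{proof}

Let $\mathcal Q$ be a $(\fg,K)$-module. Suppose that a map $\mathcal Q/\bar\fu\mathcal Q\to\mathcal Q_0$ of $(\fl,K_L)$-modules induces an isomorphism $\mathcal Q\cong\Ind_{K_L}^K\mathcal Q_0$ of $K$-modules. Then restriction identifies the $(\fg,K)$-cochains with values in $\Hom(V,\mathcal Q)$ and the $(\fl+\bar\fu,K_L)$-cochains with values in $\Hom(V,\mathcal Q_0)$. The Hochschild--Serre spectral sequence becomes
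\begin{align}\label{HS}
\Ext^i_{\fl,K_L}\big(H_j(\bar\fu,V),\mathcal Q_0\big)\Longrightarrow\Ext^{i+j}(V,\mathcal Q).
\end{align}
An element of $\fa_P$ acts on the left side in the same way through either argument.

\begin{lemma}\label{orth}
Let $I=\Ind_{\bar P}^G(\sigma\otimes e^\nu)$, with $\sigma$ tempered and $\re\nu$ dominant, and let $2<p<\infty$. If $p>p(\re\nu)$, then $I\in\cC_p$. If $p\le p(\re\nu)$, then $\Ext^*(V,I)=0$ for every $V\in\cC_p$.
\end{lemma}
\begin{proof}
The first assertion follows from the estimate in (H3). Suppose that $\Ext^*(V,I)\neq0$ with $V\in\cC_p$. Apply \eqref{HS} with $\mathcal Q_0=\sigma\otimes e^{\nu-\rho_U}$. By (H1) and (H2),
\begin{align}\label{strict}
\re\nu(H_\alpha)<\big(1-\tfrac2p\big)\rho(H_\alpha)
\end{align}
whenever $H_\alpha\in\fa_P$. Any other $H_\alpha$ equals $H'+H''$, where $H'\in\fa_P$ is dominant and $H''$ is a fundamental coweight of $L$. Since $\nu(H'')=0<\rho(H'')$, inequality \eqref{strict} holds for this $\alpha$ too. Hence $p>p(\re\nu)$.
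\end{proof}

If $\pi$ is irreducible with trivial infinitesimal character, then its parameter $\nu$ in (H3) is the restriction of some $\rho_\fb$. So $\nu_\pi=\nu_Q$ for some $Q$, and the lemma gives, for $p>2$,
\begin{align}\label{crit}
\pi\in\cC_p\iff p>p_Q.
\end{align}

\section{Convolution algebras and homotopy operators}

In this section $L$ is a standard Levi subgroup, possibly $G$ itself. Let $V$ be a Harish-Chandra module for $L$ on which the Casimir element $\Omega$ acts by a real scalar $c_0$. Resolve $V$ by the projective modules $U(\fl)\otimes_{U(\fk_L)}W_j$, where the $W_j$ are finite dimensional $K_L$-modules. If $\dim V<\infty$, we take the standard resolution, with $W_j=\Lambda^j(\fl/\fk_L)\otimes V$. For a Banach representation $E$ with smooth vectors $E^\infty$, the complex
$$C^j(E):=\Hom_{K_L}(W_j,E^\infty)$$
computes $\Ext^*_{\fl,K_L}(V,E^\infty)$. Call its differential $D$.

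The $W_j^*$ define homogeneous vector bundles on $L/K_L$. Let $\cD$ be the algebra of invariant operators between these bundles which are given by convolution with compactly supported distributions on $L$. Let $\cD_0\subset\cD$ be the ideal of operators with smooth kernels. Then $\cD$ acts on $C^*(E)$, and $D\in\cD$.

The operator $\Delta:=c_0-\Omega$ is formally self-adjoint and of Laplace type on each bundle. It annihilates $V$, so $\Delta=DS_0+S_0D$ for some invariant differential operator $S_0$. Choose an even function $\phi$ with $\hat\phi\in C_c^\infty(\IR)$ and $\phi(0)=1$, and put $\psi(s):=(1-\phi(s))/s^2$. By finite propagation speed, $R:=\phi(\sqrt\Delta)$ lies in $\cD_0$ and $\psi(\sqrt\Delta)$ lies in $\cD$. Both are central, because $\Delta$ is. With $S:=S_0\psi(\sqrt\Delta)$, we obtain
\begin{align}\label{param}
1-R=DS+SD.
\end{align}

Take $L=G$ and $V=\IC$, so that $D=d$ and $S_0=d^*$. Then $S$ has an integrable kernel, and $R$ maps $L_p$ forms continuously to $C^*(L_q(G))$ for every $q\geq p$. Here $G$ acts on $L_q(G)$ by right translation. Thus \eqref{param} shows that $C^*(L_p(G))\subset C_p^*(X)$ is a continuous homotopy equivalence, compatible with left translation. We use the two complexes interchangeably.

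A \emph{weight} is a positive continuous $K_L$-biinvariant function $\omega$ on $L$ such that $\omega(xgy)/\omega(g)$ is bounded for $g\in L$ and $x,y$ in any compact set. We say that $\omega$ \emph{controls} $E$ if
$$\|E(f)\|\le C\int_L\ \sup_{k,k'\in K_L}|f(kgk')|\ \omega(g)\,dg\qquad\text{for all }f\in C_c^\infty(L).$$
This property passes to subquotients, and it implies that the coefficients of $E$ are $O(\omega)$. For $p\geq2$ and a suitable $N$, define a weight by
$$\omega_p(\exp H):=(1+|H|)^Ne^{-\frac2p\rho_L(H)},\qquad H\ L\text{-dominant}.$$
Herz's majorization principle \cite{Her70}, together with Harish-Chandra's bound for spherical functions, says that convolution with a biinvariant function $f\geq0$ has norm at most $C\int f\omega_p$ on $L_p(L)$ and on $L_{p'}(L)$. So $\omega_p$ controls both spaces. When $L=G$, we have $\omega_p\in L_q(G)$ for every $q>p$.

\begin{proposition}\label{detect}
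Let $\omega$ control $E$. Suppose that $\Ext^j_{\fl,K_L}(V,\pi)=0$ for all $j\le k$ and all irreducible Harish-Chandra modules $\pi$ whose coefficients are $O(\omega)$. Then there is a continuous operator $h$ of degree $-1$ such that
$$Dh+hD=1\quad\text{on }C^j(E),\ j\le k.$$
It is a pointwise limit of elements of $\cD$. If $\dim V<\infty$, the same statement holds with $j\geq k$ in place of $j\le k$.
\end{proposition}
\begin{proof}
Put $W:=\bigoplus_{j\le k+1}W_j$, restrict $\cD$ to these degrees, and let $e_j$ be the projection onto degree $j$. Let $\cA$ be the norm closure of $\IC+\cD_0$ in the bounded operators on $\Hom_{K_L}(W,E)$. Then $\cD':=\cD+\cD_0\cA\cD_0$ is an algebra of continuous operators on $\Hom_{K_L}(W,E^\infty)$. Its elements are pointwise limits of elements of $\cD$. They commute with $R$, and $\cD'R\subset\cA\cD_0$.

We construct the components $h_j=he_j\in\cD'$ inductively, starting from $h_0=0$. Suppose that $h_0,\dots,h_j$ satisfy the homotopy identity in degrees below $j$, where $j\le k$. Put $\Pi:=e_j-Dh_j$. Then $\Pi D=0$, $\Pi^2=\Pi$, and $D\Pi=De_j$. We must solve $h_{j+1}D=\Pi$. By \eqref{param},
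\begin{align}\label{PS}
(1-R)\Pi=\Pi SDe_j.
\end{align}
We claim that there are $a,b\in\cA$ with
\begin{align}\label{unit}
1=a(1-R\Pi)+bRDe_j.
\end{align}
Granting this, multiply on the right by $\Pi$ and use \eqref{PS} to get $\Pi=(a\Pi S+bR)De_j$. Since $\Pi=(1+R)(1-R)\Pi+R\Pi R$, we may take
$$h_{j+1}:=e_j\big[(1+R)\Pi S+R(a\Pi S+bR)R\big]e_{j+1}\in\cD'.$$

Suppose that \eqref{unit} has no solution. Then some maximal left ideal of the Banach algebra $\cA$ contains $1-R\Pi$ and $RDe_j$. The quotient is a simple Banach module $\Sigma$, with a vector $v\neq0$ such that $R\Pi v=v$ and $RDe_jv=0$. Central elements of $\cA$ act on $\Sigma$ by scalars. From $(R\Pi)^2=R\cdot R\Pi$ we see that $R$ acts by $1$. Therefore $\cD'$ acts on $\Sigma$ through $x\mapsto xR$, the center of $U(\fl)$ acts by a character, and
\begin{align}\label{vv}
\Pi v=v,\qquad Dv=0.
\end{align}

We now identify $\Sigma$. Fix $0\ne\xi\in\Sigma^*$. For $u\in\Sigma$, the functional $x\mapsto\xi(xu)$ on $\cD_0$ is integration of the kernel of $x$ against a biequivariant function $f_u:L\to\End(W^*)$. This function is $O(\omega)$, because $\omega$ controls $E$. It is an eigenfunction of the center of $U(\fl)$, and so it is analytic. If $u\neq0$, then $\cD_0u$ is dense in $\Sigma$, so $f_u\neq0$. Thus $u\mapsto f_u$ embeds the $\cD$-module $\Sigma$ in $\Hom_{K_L}(W,V')$, where $V'$ consists of the left equivariant, right $K_L$-finite functions $L\to W$ with the given infinitesimal character.

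By Harish-Chandra's finiteness theorem, $V'$ has finite length. For each constituent $\pi$ of $V'$, the space $\Hom_{K_L}(W,\pi)$ is either zero or a finite dimensional simple $\cD$-module. Hence $\Sigma$ is finite dimensional, is simple over $\cD$, and is isomorphic to one of these spaces. The entries of the $f_u$ are then coefficients of the corresponding $\pi$. All its coefficients are obtained from these by two-sided differentiation and $K_L$-translation, so they are $O(\omega)$ by elliptic estimates.

By hypothesis $(\Sigma,D)$ is exact in degree $j$. So \eqref{vv} gives $v=Du$ for some $u$, and $v=\Pi Du=0$. This contradiction proves \eqref{unit}.

For the last assertion, let $W$ be the sum of all the $W_j$. Use descending induction, with $\Pi:=e_j-h_{j+1}D$ and right ideals. The same argument shows that a simple right module on which $R=1$ is finite dimensional. It is therefore dual to one of the left modules above, and the rest of the proof is unchanged.
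\end{proof}

\section{Changing the weight}

Fix $2<p<\infty$. For $g\in G$, let $H(g)$ be the dominant element of $\fa$ with $g\in K\exp (H(g))K$. Let $\lambda$ be a nonnegative integer combination of simple roots. Define $\cL_\lambda$ to be the space of smooth $K\times K$-finite functions $f$ on $G$ such that
$$e^{-\lambda(H(\cdot))}\,uf\in L_p(G)\quad\text{for every two-sided derivative }u\in U(\fg\oplus\fg).$$
Put $\cL_\infty:=\bigcup_\lambda\cL_\lambda$. These spaces are $(\fg,K)$-modules for both the left and the right action.

The left and right Casimir operators agree. Hence, on functions of fixed $K\times K$-type, the left and right invariant Laplacians of $G$ differ by a constant. By elliptic regularity, the right derivatives alone therefore define the same space, and the same topology on each $K\times K$-type. In particular, $\cL_0$ is the space of $K\times K$-finite vectors in $L_p(G)^\infty$.

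\begin{proposition}\label{wall}
Let $V\in\cC_p$. For the right action, $\Ext^*(V,\cL_\lambda/\cL_0)=0$ for every $\lambda$. For both actions, $\Ext^*(V,\cL_\infty/\cL_0)=0$.
\end{proposition}
\begin{proof}
The functor $\Ext^*(V,\cdot)$ commutes with direct limits. Inversion on $G$ preserves $\cL_0$ and $\cL_\infty$ and exchanges the two actions. So it suffices to show that $\Ext^*(V,\mathcal Q)=0$ for the right action on $\mathcal Q:=\cL_{\lambda+\alpha}/\cL_\lambda$, where $\alpha$ is simple. We do this by showing that $\mathcal Q$ is an induced module.

Put $\tau(g):=\alpha(H(g))$. Let $\cM_\lambda\subset\cL_\lambda$ consist of the functions vanishing on $\{\tau<1\}$. Smoothing the indicator function of $\{\tau>2\}$ on both sides gives a biinvariant cutoff with bounded two-sided derivatives. Multiplying by it, we see that $\mathcal Q=\cM_{\lambda+\alpha}/\cM_\lambda$.

Let $P=LU$ be the standard parabolic subgroup with $\fa_P=\IR H_\alpha$. For $l\in L$, define $H_L(l)$ by the Cartan decomposition of $L$, and put $L^+:=\{l:\alpha(H_L(l))>0\}$. On $L^+$ we have $H_L=H$. The map $(k_1,l,k_2)\mapsto k_1lk_2$ makes $K\times L^+\times K$ a principal $K_L\times K_L$-bundle over $\{\tau>0\}$. Where $\tau\geq1$, Haar measure is comparable to $e^{2\rho_U(H(l))}dk_1\,dl\,dk_2$.

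For $l\in L^+$, the operator $B:=\Ad(l)|_{\bar\fu}$ has norm $e^{-\tau(l)}$ and adjoint $\Ad(\theta l^{-1})|_{\bar\fu}$. Given $Y\in\bar\fu$, put $Y':=(1-B^*B)^{-1}Y$. A direct computation gives
\begin{align}\label{Y}
Y=\Ad(l^{-1})(1+\theta)BY'-(1+\theta)B^*BY'.
\end{align}
Since $1+\theta$ takes values in $\fk$, this expresses the right derivative along $Y$ at $k_1l$ through derivatives in $k_1$ and $k_2$. Where $\tau\geq1$, the multipliers which occur and all their two-sided $\fl$-derivatives are $O(e^{-\tau})$. Now $\fg=\fk+\fl+\bar\fu$, and left derivatives can be treated symmetrically. It follows that $\cM_\lambda$ may equally be defined using derivatives in $k_1$ and $k_2$ and two-sided $\fl$-derivatives in $l$.

Let $\cN_\lambda$ be the space of smooth functions $F(k,l)$ on $K\times_{K_L}L$ which are left $K$-finite and right $K_L$-finite, vanish where $\alpha(H_L(l))<1$, and satisfy
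$$e^{(\frac2p\rho_U-\lambda)(H_L(l))}\,uF\in L_p(K\times L)\quad\text{for all }u\in U(\fl\oplus\fl).$$
We have just seen that restriction to $k_2=1$ induces $\cM_\lambda\cong\Ind_{K_L}^K\cN_\lambda$. Restriction commutes with the right action of $(\fl,K_L)$, and by \eqref{Y} it maps $\bar\fu\cM_{\lambda+\alpha}$ into $\cN_\lambda$. So \eqref{HS} applies to $\mathcal Q$, with $\mathcal Q_0:=\cN_{\lambda+\alpha}/\cN_\lambda$.

For $t\geq0$, the map $F\mapsto F(k,l\exp(-tH_\alpha))$ preserves the support condition. It multiplies each seminorm of $\cN_\lambda$ by $e^{t(\frac2p\rho-\lambda)(H_\alpha)}$. Therefore, if $\re z<-\frac2p\rho(H_\alpha)$, the operator $H_\alpha-z$ is invertible on $\cN_\lambda$ and on $\cN_{\lambda+\alpha}$, with inverse
$$F\longmapsto\int_0^\infty e^{zt}F(k,l\exp(-tH_\alpha))\,dt.$$
By (H1) and (H2), a product of such operators $H_\alpha-z$ annihilates $H_*(\bar\fu,V)$. The same product is invertible on $\mathcal Q_0$. Hence the left side of \eqref{HS} vanishes.
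\end{proof}

\section{Reduced cohomology}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $C^*$ and $C^*_\infty$ be the $(\fg,K)$-cochain complexes of $\cL_0$ and $\cL_\infty$ for the right action. The left action makes them complexes of $(\fg,K)$-modules. The complex $C^*$ consists of the left $K$-finite forms in $C^*(L_p(G))$.

\emph{Step 1. $H^*(C^*)$ is admissible.} Fix a left $K$-type $\delta$, and write $\cL_\lambda(\delta)$ for the isotypic component. The contragredient of $I^*_\cB$ is a finite resolution of $\IC$. So it suffices to show that each $\Ext^j(I_Q^\vee,\cL_0(\delta))$ is finite dimensional.

Suppose $p_Q>p$, and choose $q\in(p,p_Q)$. An irreducible module $\pi$ with coefficients $O(\omega_p)$ lies in $\cC_q$. By Lemma \ref{orth},
$$\Ext^*(I_Q^\vee,\pi)=\Ext^*(\pi^\vee,I_Q)=0.$$
Proposition \ref{detect} gives $\Ext^*(I_Q^\vee,L_p(G)^\infty)=0$, and the $\delta$-isotypic summand vanishes too.

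Suppose $p_Q<p$, so that $I_Q^\vee\in\cC_p$. Resolve $I_Q^\vee$ as in Section 3. By Proposition \ref{wall}, the inclusion of Fr\'echet complexes
$$\Hom_K(W_*,\cL_0(\delta))\subset\Hom_K(W_*,\cL_{2\rho}(\delta))$$
is a quasi-isomorphism. By \eqref{param}, so is the map $R$ between them. This map sends the $L_p$ unit ball to a bounded subset of the first complex. Such a subset is relatively compact in the second complex, by Rellich's lemma and the decay of $e^{-2\rho(H(g))}$. The finiteness theorem of L.~Schwartz now shows that the cohomology is finite dimensional in each degree.

\emph{Step 2. $H^k(C^*)$ is the $K$-finite part of $H^k_{p,red}(X)$, and it lies in $\cC_p$.} Each isotypic subcomplex of $C^*$ is a Fr\'echet complex with finite dimensional cohomology, so its differentials have closed range. The isotypic projections are continuous and commute with $d$, and the first assertion follows.

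By Wigner's lemma, $H^k(C^*)$ has trivial infinitesimal character. Being admissible, it has finite length. The Banach representation $H^k_{p,red}(X)$ is a subquotient of finitely many copies of $L_p(G)$, so its coefficients are $O(\omega_p)$. Thus $H^k(C^*)\in\cC_q$ for every $q>p$. Since $p$ is not critical, \eqref{crit} gives $H^k(C^*)\in\cC_p$.

\emph{Step 3. $C^*_\infty$ is a resolution of $\IC$.} The constants lie in $\cL_\infty$. Let $z\in C^k_\infty$ be closed, with $k>0$. By the Sobolev inequality, $z$ grows at most exponentially. Contraction along geodesics to the base point does not increase distances and commutes with $K$. It therefore yields a $K$-finite primitive $\beta$ of at most exponential growth. By \eqref{param}, $z=d(R\beta+Sz)$, and $R\beta+Sz\in C_\infty^{k-1}$.

\emph{Step 4. Comparison with the Cousin complex.} We work in the bounded derived category of $(\fg,K)$-modules. Let $B^*$ be a complex with cohomology in $\cC_p$. Each term of $C^*_\infty/C^*$ is a summand of finitely many copies of $\cL_\infty/\cL_0$. By Proposition \ref{wall}, there is no nonzero morphism from $B^*$ to any shift of $C^*_\infty/C^*$. By Lemma \ref{orth}, the same holds for $I^*_\cB/I^*_{Z_p}$. Hence there are isomorphisms
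$$\Hom(B^*,C^*)\cong\Hom(B^*,\IC)\cong\Hom(B^*,I^*_{Z_p}),$$
natural in $B^*$. Both $C^*$ and $I^*_{Z_p}$ have cohomology in $\cC_p$, so Yoneda's lemma shows that they are isomorphic. Thus $H^k(C^*)\cong H^k_{Z_p}(\cB,\cO)$.

By (H4), the latter is the space of global sections of $\mathcal H^k_{Z_p}(\cO)$, and it vanishes only if the sheaf does. Since $K$-finite vectors are dense in $H^k_{p,red}(X)$, the last assertion follows.
\end{proof}

No orbit has codimension greater than $\frac{n-\ell}2$, and $Z_p$ is the union of the closed orbits when $p$ is slightly larger than $2$. So \eqref{cousin} and \eqref{duality} give the following, for every $G$.

\begin{corollary}
Let $1<p<2$, with $p'$ not critical. Then $H^k_{p,red}(X)=0$ for $k<\frac{n+\ell}2$. If $p$ is close to $2$, then $H^k_{p,red}(X)\neq0$ exactly for $k=\frac{n+\ell}2$.
\end{corollary}

\section{The first nonvanishing degree}

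\begin{proof}[Proof of Theorem \ref{thmB}]
Choose $q>p$ such that $(p,q]$ contains no critical exponent. Then $Z_q$ has codimension $c$. For $\pi\in\cC_q$, Lemma \ref{orth} gives
$$\Ext^j(\IC,\pi)=\Ext^j(\pi^\vee,\IC)=\Ext^j(\pi^\vee,I^*_{Z_q})=0\qquad\text{for }j<c.$$
Call a Banach representation $E$ \emph{small} if it is controlled by $\omega_s$ for some $s\in[2,q)$. The spaces $L_s(G)$ with $q'<s<q$ are small. For small $E$, Proposition \ref{detect} applies with $V=\IC$ and $k=c-1$. So the cohomology $H^j(E)$ of $C^*(E)$ vanishes for $j<c$, and $1-dh$ is a continuous projection of $C^c(E)$ whose kernel is the space of coboundaries. This proves the first assertion.

Suppose that $E_1$ and $E_2$ are small and that $E_1^\infty\subset E_2^\infty$ continuously. We claim that
\begin{align}\label{inj}
H^c(E_1)\to H^c(E_2)\ \text{ is injective.}
\end{align}
Indeed, construct $h$ for $E_1\oplus E_2$. As a pointwise limit of elements of $\cD$, it commutes with the inclusion. If $z\in C^c(E_1)$ is exact in $C^*(E_2)$, then $z=dhz$ with $hz\in C^{c-1}(E_1)$.

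Now let $p>2$. Recall that $\mathcal H^{\codim Z}_Z(\cO)\neq0$ for every nonempty closed $Z\subset\cB$. Suppose that an orbit $Q$ of codimension $c$ has $p_Q<p$. Choose a noncritical $s\in(p_Q,p)$. Then $Z_s$ has codimension $c$, so $H^c_s(X)\neq0$ by Theorem \ref{thmA}. By \eqref{inj}, $H^c_p(X)\ne0$.

Suppose instead that every orbit of codimension $c$ in $Z_q$ has $p_Q=p$. For $s\in(p,q)$, the group $H^c_s(X)$ is Hausdorff and nonzero. By Theorem \ref{thmA}, its $K$-finite part is a submodule of $I^c_{Z_q}$, which is a sum of modules $I_Q$ with $p_Q=p$.

Assume that $H^c_p(X)\neq0$. This group is Hausdorff, so by \eqref{inj} it contains an irreducible Harish-Chandra module $J$ which embeds in such an $I_Q$. The projection $1-dh$ commutes with left translation, and so it embeds $J$ in $\Hom_K(\Lambda^c(\fg/\fk),\cL_0)$. Evaluation at the identity is a $K$-finite functional on $J$. Hence the components of these forms are coefficients of $J$, composed with inversion. Since they lie in $\cL_0$, so do all coefficients of $J$. Thus $J\in\cC_p$, which contradicts Lemma \ref{orth}. Therefore $H^c_p(X)=0$.

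Finally, assume that $T^{c+1}_p(X)=0$. Let $\eta:=(1+\operatorname{dist}(o,\cdot)^2)^{1/2}$, where $o$ is the base point. The differential $d_\epsilon:=d+\epsilon\,d\eta\wedge$ is a bounded perturbation of $d$ on the Banach complex $C^*_p(X)$. Suppose $z\in C_p^c(X)$ and $d_\epsilon z=0$, so that $\|dz\|\le C\epsilon\|z\|$. Since $T_p^{c+1}(X)=0=H^c_p(X)$, the open mapping theorem gives $\beta$ with
$$\|\beta\|\le C\|z\|,\qquad\|z-d_\epsilon\beta\|\le C\epsilon\|z\|.$$
Iterating, we find that $d_\epsilon$ is exact in degree $c$ for small $\epsilon>0$. Conjugating by $e^{\epsilon\eta}$ and using \eqref{param}, we get $H^c(E)=0$ for $E:=e^{\epsilon\eta}L_p(G)$.

This $E$ is controlled by $e^{\epsilon|H(g)|}\omega_p(g)$, so it is small for small $\epsilon$. By H\"older's inequality it contains $L_s(G)$ for $s>p$ close to $p$. Since $H^c_s(X)\neq0$, this contradicts \eqref{inj}.
\end{proof}

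The next lemma shows that $c\geq r$.

\begin{lemma}\label{rank}
If $p_Q<\infty$, then $\codim Q\geq r$.
\end{lemma}
\begin{proof}
A proper irreducible closed subset of $\cB$ gains a dimension when it is saturated along the $\mathbb P^1$-fibration of a suitable simple root of $\fg_\IC$. Hence $\overline Q$ maps onto a partial flag variety whose Levi type consists of at most $\codim Q$ simple roots.

Suppose $\codim Q<r$. Then some restricted simple root $\alpha$ is not the restriction of any of these. Take $P=LU$ with $\fa_P=\IR H_\alpha$. Then $Q$ maps onto the open $K_\IC$-orbit in the variety of conjugates of $(\fl+\bar\fu)_\IC$. That orbit contains $(\fl+\bar\fu)_\IC$ itself, because $\fg=\fk+\fl+\bar\fu$. So $Q$ contains some $\fb\subset(\fl+\bar\fu)_\IC$, and after conjugating by $(K_L)_\IC$ we may take $\fh\subset\fl$. Then $\rho_\fb(H_\alpha)=\rho(H_\alpha)$. Hence $\nu_Q(H_\alpha)\geq\rho(H_\alpha)$ and $p_Q=\infty$.
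\end{proof}

Thus, for $p>2$, we have $H^r_p(X)\ne0$ if and only if $p>p_Q$ for some orbit of codimension $r$.

\begin{corollary}\label{SL}
Let $m\geq3$ and $1<p<\infty$. For $X=SL_m(\IR)/SO(m)$, we have $H^{m-1}_p(X)\neq0$ if and only if $p>m-1$. For $X=SL_m(\IC)/SU(m)$, we have $H^{m-1}_p(X)\neq0$ if and only if $p>2(m-1)$.
\end{corollary}
\begin{proof}
The case $p\le2$ follows from Theorem \ref{thmC}, proved below. It remains to minimize $p_Q$ over the orbits of codimension $m-1$.

In the complex case the orbits are labeled by permutations $w\in S_m$, and the codimension is the length of $w$. In the real case they are labeled by involutions $w$, not always injectively. The codimension is then the rank of $w$ in the Bruhat order on involutions \cite{RS90}, which is half the sum of its length and its number of transpositions. In both cases $\nu_Q$ is conjugate to $\pm\frac12(\rho+w\rho)$, so
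$$p_Q=\max_{1\le j<m}\frac{2j(m-j)}{g_j},\qquad g_j:=\min_{|A|=j}\ \sum_{i\in A}(i+w(i))-j(j+1).$$
If $p_Q<\infty$, then $w$ involves every simple reflection. In codimension $m-1$, each of them therefore occurs exactly once in a reduced word, or reduced involution word, for $w$.

In the complex case this forces $w(1)=2$ or $w(2)=1$. So $g_1=1$ and $p_Q\geq2(m-1)$. The cycle $i\mapsto i+1$ has $g_j=\min(j,m-j)$ and attains this bound.

In the real case, $g_1\geq3$ would imply $w\geq(14)(23)$. The latter has rank $4$ and involves only three simple reflections, which contradicts the subword property. So $g_1\le2$ and $p_Q\geq m-1$. The transposition $(1\,m)$ has rank $m-1$ and $g_j=\min(2j,m-1,2m-2j)$, and it attains this bound.
\end{proof}

\section{Vanishing up to the middle dimension}

By \eqref{duality}, Theorem \ref{thmC} concerns high degrees for $p\geq2$. We apply Proposition \ref{detect} to a Levi subgroup in place of $G$. For a standard parabolic subgroup $P=LU$, define
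$$k_P:=\sup\big\{k:\ H^k(\fg,K;\Ind_P^G\pi)\neq0\text{ for some irreducible }\pi\text{ with }\nu_\pi\le0\big\}.$$

\begin{proposition}\label{levi}
Suppose that $2\rho_L\le\rho$ and $2\le p<\infty$. Then $H^k_p(X)=0$ for $k>k_P$. Moreover, $H^k_{p,red}(X)=0$ for $k\geq k_P$, $k\neq\frac n2$.
\end{proposition}
\begin{proof}
Write $X=P/K_L$, and regard forms as $(\fl+\fu,K_L)$-cochains with values in functions on $P$. With respect to left Haar measure, right translation by $L$ on $L_p(P)$ is a multiple of the regular representation on $L_p(L)$, twisted by $e^{\frac2p\rho_U}$. Let $E_{p,m}$ be the Banach space of functions whose right $\fu$-derivatives of order at most $m$ lie in $L_p(P)$. By Herz's estimate, this representation of $L$ is controlled by the weight
$$e^{\frac2p\rho_U}(l)\ \omega_p(l)\ \max\big(1,\|\Ad(l^{-1})|_\fu\|\big)^m.$$
At $l=\exp H$, with $H$ dominant for $G$, the last factor equals $1$. Since $\rho_U-\rho_L=\rho-2\rho_L\geq0$, the weight is there at most $(1+|H|)^Ne^{(\rho_U-\rho_L)(H)}$.

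Let $\omega$ be the sum of these weights for the exponents $p$ and $2$. Suppose that $\pi$ is irreducible and that $\pi\otimes e^{\rho_U}$ has coefficients $O(\omega)$. By (H3), $\nu_\pi(H)\le0$ for all $G$-dominant $H\in\fa_\pi$. Orthogonal projection to $\fa_\pi$ preserves $G$-dominance and does not change the value of $\nu_\pi$. Hence $\nu_\pi\le0$. So for $k>k_P$,
\begin{align}\label{leviV}
\bigoplus_{i+j=k}H^j\big(\fl,K_L;\pi\otimes e^{\rho_U}\otimes H^i(\fu)\big)=H^k(\fg,K;\Ind_P^G\pi)=0.
\end{align}

Write $d=d_0+d_1$, where $d_0$ is the differential obtained by letting $\fu$ act trivially on functions. Then $d_1=\sum_iY_i^*\wedge Y_i$ for a basis $\{Y_i\}$ of $\fu$. Grade $\Lambda^*\fu^*$ by an element of $\fa_P$ which is positive on $\fu^*$. The operator $d_0$ preserves this grading, and $d_1$ strictly raises it. As a complex of $L$-modules, $\Lambda^*\fu^*$ is the sum of $H^*(\fu)$ and a contractible complex.

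Apply Proposition \ref{detect} to $E_{p,m}\oplus E_{2,m}$ and to the irreducible summands of $H^*(\fu)^*$. By \eqref{leviV}, we obtain continuous operators $h_m$ which preserve the grading and satisfy
$$d_0h_m+h_md_0=1$$
on cochains of degree greater than $k_P$ with values in $E_{p,m}^\infty$ or $E_{2,m}^\infty$. Here smoothness refers to $L$. Since $h_m$ is a limit of convolutions, its two actions agree on the intersection.

Let $z$ be a $d$-closed cochain of degree greater than $k_P$, with values in $E^\infty_{p,m}$. Its component of lowest grade is $d_0$-closed. So $z-dh_mz$ is closed, has values in $E^\infty_{p,m-1}$, and begins in a higher grade. Start with $m$ larger than the number of grades, and iterate. For every closed $z\in C^k(L_p(G))$ with $k>k_P$, this produces a primitive $hz\in L_p$. It depends linearly and continuously on $z$, and it lies in $L_2$ when $z$ has compact support. The first assertion follows.

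Now let $z\in C^k(L_p(G))$ be closed, with $k\geq k_P$ and $k\neq\frac n2$. Choose compactly supported forms $z_i$ converging to $z$ in $C^k(L_p(G))$. The forms $y_i:=z_i-hdz_i$ are closed, lie in $L_2$, and converge to $z$ in $L_p$. We have $H^k_{2,red}(X)=0$, and $R:L_2\to L_p$ is bounded. So each $Ry_i$ is zero in $H^k_{p,red}(X)$. Hence so is $Rz$, which is cohomologous to $z$.
\end{proof}

Assume from now on that the simple factors of $\fg$ are classical. Using the low dimensional isomorphisms, we may suppose that the only types $D_l$ which occur have $l\geq4$. We choose $P$ factor by factor. For $\mathfrak{sl}_m(\mathbb F)$, with $\mathbb F=\IR,\IC,\mathbb H$, take the stabilizer of a subspace of dimension $\lfloor m/2\rfloor$. Every other factor preserves a nondegenerate form, and we take the stabilizer of a maximal isotropic subspace.

In the usual coordinates, $\rho-2\rho_L$ is obtained from $\rho$ by reversing the entries within each general linear block of $L$. For $\mathfrak{sl}_m(\mathbb F)$, the entries are positive in the first block and nonpositive in the second, with sum zero. In the other cases they are all nonnegative. So all partial sums are nonnegative. For restricted roots of type $D_r$ we also need $0+1+\dots+(r-2)\geq r-1$, which holds because $r\geq4$. Thus $2\rho_L\le\rho$.

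\begin{lemma}\label{count}
For this choice of $P$, we have $2k_P\le n+e$.
\end{lemma}
\begin{proof}
Let $\pi$ attain the maximum $k=k_P$, and write it as a quotient of an induced module as in (H3). The constituents $\pi'$ of the kernel satisfy $\nu_{\pi'}\le0$, so they contribute no cohomology in degree $k+1$. By the long exact sequence,
$$H^k\big(\fg,K;\Ind_{P'}^G(\sigma\otimes e^\nu)\big)\neq0,$$
where $P'=M'A'U'\subset P$ is standard, $\sigma$ is in the discrete series, and $\re\nu=\nu_\pi$.

Let $\fh$ be the sum of $\fa'$ and a Cartan subalgebra of $\mathfrak m'$ contained in $\fk$. By \cite[III.3.3 and III.5.1]{BW00}, there is a half sum $\Lambda$ of a positive system of roots of $\fh$ such that $\mu:=\Lambda|_{\fa'}=-\nu$ and
$$k\le\tfrac12\dim\big(M'/(K\cap M')\big)+\dim\fa'+\#\{\beta\in\fu':\langle\Lambda,\beta\rangle<0\}.$$
Here we identify a sum of root spaces with its set of roots. Put
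$$\Psi:=\{\beta:\langle\Lambda,\beta\rangle>0>\langle\theta\Lambda,\beta\rangle\},\qquad s:=2|\Psi\cap\fu|-|\Psi|.$$
Since $-\theta$ permutes the roots of $\fu'$, and $\fu\subset\fu'$, we have
$$\sum_{\beta\in\fu'}\operatorname{sgn}\langle\Lambda,\beta\rangle=|\Psi\cap\fu'|-|\Psi\cap\bar\fu'|\geq s.$$
As $n=\dim\big(M'/(K\cap M')\big)+\dim\fa'+\dim\fu'$, it follows that
$$2k\le n+\dim\fa'-s.$$
It remains to prove that $\dim\fa'-s\le e$. These quantities are additive, so we may assume that $\fg$ is simple.

Write $\theta\Lambda=v\Lambda$, with $v$ in the Weyl group of $\fg_\IC$. Then $v^{-1}\theta$ is the diagram automorphism determined by $\theta$, and its fixed space has codimension $\ell$. Hence
$$\dim\fa'=\rank(1-\theta|_\fh)\le\ell+\rank(1-v).$$
Also $\dim\fa'\le r$, and $r=\ell$ if $\fg$ is complex. So it suffices to prove, on each simple ideal of $\fg_\IC$, that
\begin{align}\label{goal}
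s\geq\rank(1-v)\ \text{ in types }A,B,C,\qquad s\geq0\ \text{ in type }D.
\end{align}

Let $\epsilon_1,\dots,\epsilon_N$ be the weights of the defining representation of the ideal, omitting the zero weight in type $B$. Order them so that $x_i:=\langle\Lambda,\epsilon_i\rangle$ is nonincreasing. In types $B,C,D$ we then have $\epsilon_{\bar\imath}=-\epsilon_i$, where $\bar\imath:=N+1-i$. Define $w\in S_N$ by $\langle\theta\Lambda,\epsilon_i\rangle=x_{w(i)}$. In types $A,B,C$, this is the permutation of the weights induced by $v^{-1}$. In type $D$ two of the $x_i$ vanish, and we choose $w$ to commute with $i\mapsto\bar\imath$ and to fix every $i$ with $x_{w(i)}=x_i$. Then $\mu_i:=\langle\mu,\epsilon_i\rangle=\frac12(x_i-x_{w(i)})$ has the sign of $w(i)-i$.

We know that $\mu\geq0$ and that $-\mu$ is $L$-dominant. In the usual coordinates on $\fa$, the first condition makes the first entry of $\mu$ nonnegative, and for $\mathfrak{sl}_m(\mathbb F)$ it makes the last entry nonpositive. The second condition says that the entries are nondecreasing within each block. Now $P$ is the stabilizer of a flag with two or three steps in the defining representation. We conclude that $\mu_i\geq0$ on the first step, $\mu_i\le0$ on the last step, and $\mu_i=0$ on the middle step.

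Partition the indices into $A_+$, containing the first step, and $A_-$, containing the last. In types $B,C,D$, do this so that $i\mapsto\bar\imath$ exchanges the two parts. An inversion of $w$ is a pair $i<j$ with $w(i)>w(j)$, and it satisfies $\mu_i>\mu_j$. Call it \emph{mixed} if $i\in A_+$ and $j\in A_-$. No inversion has $i\in A_-$ and $j\in A_+$. The roots in $\Psi$ are the roots which are positive multiples of $\epsilon_i-\epsilon_j$ for an inversion $(i,j)$. If the inversion is mixed, then $i$ and $j$ lie in different steps, and the root lies in $\fu$.

Let $a$ be the number of inversions and $b$ the number of mixed ones. Sum the identity
$$w(i)-i=\#\{j>i:w(j)<w(i)\}-\#\{j<i:w(j)>w(i)\}$$
over $i\in A_+$. The inversions inside $A_+$ cancel, and we get $2b=\sum_{i=1}^N|w(i)-i|$. Let $t$ be $N$ minus the number of cycles of $w$. The inequality of Diaconis and Graham \cite{DG77} states that $a+t\le\sum_i|w(i)-i|$. Hence
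$$2b-a\geq t.$$
In type $A$, we have $s\geq2b-a$ and $t=\rank(1-v)$, which gives \eqref{goal}.

In the other types, let $f$ be the number of inversions of the form $(i,\bar\imath)$. These are all mixed. Each gives one root in types $B$ and $C$, and none in type $D$. The remaining inversions give each of their roots twice. Therefore
$$s\geq\tfrac12(t+f)\ \text{ in types }B,C,\qquad s\geq\tfrac12(t-f)\ \text{ in type }D.$$
In type $D$, the permutation $w$ moves at least $2f$ indices, so $t\geq f$.

In types $B$ and $C$, decompose the signed permutation $v$ into cycles. A positive cycle of length $j$ contributes $2j-2$ to $t$ and $j-1$ to $\rank(1-v)$. A negative cycle of length $j$ contributes $2j-1$ to $t$, at least $1$ to $f$, and $j$ to $\rank(1-v)$. So $\frac12(t+f)\geq\rank(1-v)$, and \eqref{goal} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $1<p\le2$ and $k\le\frac{n-e}2$, with $k\neq\frac n2$. By Lemma \ref{count}, $n-k\geq k_P$. Proposition \ref{levi} gives $H^{n-k+1}_{p'}(X)=0$ and $H^{n-k}_{p',red}(X)=0$. By \eqref{duality}, both $T^k_p(X)$ and $H^k_{p,red}(X)$ vanish.
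\end{proof}

\begin{remark}
Several of our methods have predecessors. Detecting cohomology on irreducible representations is central to the work on unitary coefficients in \cite{BS23} and \cite{BGGS26}. Proposition \ref{detect} is a Banach counterpart, and it rests on the theory of spherical functions of Godement and Harish-Chandra \cite{God52}. Changing a weight one simple root at a time, as in Section 4, is modeled on the weighted $L_2$-cohomology of locally symmetric spaces, in particular on \cite{BC83} and \cite{Fra98}.

Proposition \ref{levi} develops the use of contracting flows in \cite{Pan08}, \cite{BR20}, and \cite{BR23}, whose infinitesimal form appears in \cite{Ste24}. The gain comes from replacing one flow by the convolution algebra of a large Levi subgroup. The proposition also applies to exceptional groups, for instance with $P$ minimal, but we have no analogue of Lemma \ref{count} that covers them all.
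\end{remark}

\end{document}
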